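\documentclass[twoside,11pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ng}[1]{O(q_{#1}^{-\infty})}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Mixing Reeb flows with finitely many closed orbits.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct, in every odd dimension at least five, $C^\infty$ Reeb flows that are mixing and have zero topological entropy and finitely many closed orbits. They include geodesic flows of Finsler metrics on $S^n$, $n\ge3$, arbitrarily close to the round metric. The same construction gives mixing Hamiltonian pseudo-rotations of $\mathbb{CP}^n$, $n\geq 2$, with zero entropy.
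\end{abstract}

\maketitle

\section{Introduction.}

\subsection{Finitely many closed orbits and mixing.}
A Hamiltonian system with very few periodic orbits can have complicated dynamics. Using the conjugation method of \cite{AK}, Katok found Finsler metrics on spheres, close to the round one, with finitely many closed geodesics and an ergodic geodesic flow \cite{Ka}; see also \cite{Zi}. The method also gives ergodic Reeb flows on odd spheres \cite{Ka,CS}. On toric manifolds it gives ergodic \emph{pseudo-rotations}, that is, Hamiltonian diffeomorphisms with finitely many periodic points \cite{LRS}.

Mixing has long been the missing property in these constructions \cite{FK}, and several theorems point against it. Pseudo-rotations with sufficiently Liouville frequencies are $C^0$-rigid: some sequence of their iterates tends uniformly to the identity. This holds on the disc \cite{Br,AFLXZ}, on $\mathbb{CP}^n$ \cite{GG}, and for pseudo-rotations obtained by the conjugation method on any closed symplectic manifold \cite{JS}. Joksimovi\'c and Seyfaddini asked whether the arithmetic hypothesis can be dropped \cite[Question 9]{JS}. The recent preprint \cite{Disc} shows that it cannot, by constructing smooth mixing pseudo-rotations of the disc and the two-sphere. In higher dimensions we know of no earlier mixing example other than products of surface maps.

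Here we obtain mixing for Reeb flows in all odd dimensions from five on, assuming only one circle symmetry besides the flow. Let $\cY$ be the set of irrational numbers whose convergents have denominators $q_n$ satisfying
\begin{equation}\label{arith}
\frac{\log q_{n+1}}{\log q_n}\longrightarrow\infty,\qquad q_{n+2}\le e^{q_n}\quad\text{for large }n .
\end{equation}
This set is uncountable and dense, since any finite continued fraction can be continued with $q_{n+1}$ comparable to $q_n^{\,n}$.

\begin{theo}\label{main}
Let $\alpha$ be a contact form on a closed connected manifold $M$ of dimension at least five. Assume that $\alpha$ is invariant under an effective action of $\TT^2=\RR^2/\ZZ^2$ with standard generators $Z_0,Z$, and that its Reeb field is $Z_0+aZ$ with $a\in\cY$. Then there are a $C^\infty$ contact form $\beta$ with $\ker\beta=\ker\alpha$ and contactomorphisms $h_n$ such that
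\begin{itemize}
\item[(i)] the Reeb flow of $\beta$ is mixing for the contact volume;
\item[(ii)] $h_n^*\beta\to\alpha$ in the $C^\infty$ topology.
\end{itemize}
This flow has zero topological entropy. If $\alpha$ has finitely many simple closed Reeb orbits, then $\beta$ has the same number of them.
\end{theo}

Every $h_n^*\beta$ has the same properties as $\beta$, so the examples accumulate on $\alpha$. In particular, from dimension three on, Katok's metrics can be made mixing.

\begin{coro}\label{finsler}
Let $n\ge3$.
\begin{itemize}
\item[(a)] The round metric of $S^n$ is a $C^\infty$ limit of Finsler metrics with exactly $2\lfloor (n+1)/2\rfloor$ prime closed geodesics, whose geodesic flows are mixing for the Liouville measure and have zero topological entropy.
\item[(b)] The round sphere of $\RR^{2n}$ is a $C^\infty$ limit of strictly convex hypersurfaces with exactly $n$ closed characteristics, whose Reeb flows are mixing and have zero topological entropy.
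\end{itemize}
\end{coro}

The proof also works in discrete time.

\begin{theo}\label{ham}
Let $(N,\omega)$ be a closed connected symplectic manifold of dimension at least four with an effective Hamiltonian circle action $(Z^s)_{s\in\RR/\ZZ}$, and let $a\in\cY$. There are a mixing $C^\infty$ Hamiltonian diffeomorphism $f$ and Hamiltonian diffeomorphisms $h_n$ such that $h_n^{-1}fh_n\to Z^a$ in $C^\infty$. The map $f$ has zero topological entropy. If the action has finitely many fixed points, then $f$ has the same number of periodic points, and all of them are fixed.
\end{theo}

On $\mathbb{CP}^n$, $n\ge2$, this gives mixing Hamiltonian diffeomorphisms with exactly $n+1$ periodic points. Our method needs a spare degree of freedom, and it says nothing about Reeb flows in dimension three.

\subsection{Rigidity in the conjugation method.}
Let $a_n$ be the convergents of $a$. At stage $n$ of the method, the frequency $a_n$ is replaced by $a_{n+1}$ and a new conjugacy is added. The next change of frequency displaces a point by about $1/q_{n+2}$ during the period $q_{n+1}$. If the flow is to be far from the identity at time $q_{n+1}$, this displacement has to be magnified by a factor of about $q_{n+2}$.

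The usual proof of convergence asks for the opposite: $q_{n+2}$ must exceed large powers of the norms of all the conjugacies already chosen. These two requirements have to be reconciled.

\subsection{Amplifiers and windows.}
We use a conjugacy $A_n$, the \emph{amplifier}, made of about $\log q_{n+2}$ small shears. It expands distances by the required factor. Its shears are switched on one after another along a slowly turning angle, so that it changes the vector field no more than a single shear does. The shears are random sinusoidal ones as in \cite{Pi}, and we estimate their effect by a negative moment of the distance between two points, as is done for stochastic flows \cite{BS}.

The amplifier is the identity on a small \emph{window} that every orbit visits. By Moser's path method \cite{Mo}, the perturbation made at stage $n+1$ can be conjugated to one supported in this window. The derivatives of $A_n$ then drop out of the estimate for stage $n+1$. They first appear at stage $n+2$, where they are harmless.

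\subsection{Combining two consecutive stages.}
As in Fayad's mixing special flows \cite{F1,F2}, we cover large times by intervals attached to the stages of the construction. Two further devices from \cite{F2} are needed: sets of small measure and large diameter, and the use at one time of two mechanisms on complementary parts of the space. Our thin sets, the \emph{cells}, are shuffled independently at random. As with Ornstein's random spacers \cite{Or}, a large deviation bound then handles all the times of an interval at once.

Let $t$ lie between $q_{n+1}/2$ and $q_{n+2}/2$. If a point and its image at time $t$ lie in distinct cells of stage $n+1$, that stage decorrelates them. If they lie in the same cell, we show that they have drifted at least $1/q_{n+2}$ apart. The amplifier $A_n$ then sends them to distinct cells of stage $n$.

\subsection{Plan of the construction.}
Section \ref{prelim} contains the notation and the lemma that moves a perturbation into a window. Section \ref{boxes} describes the coordinates and the cells. In Sections \ref{propA} and \ref{propS} we list the properties of the conjugacies and define the stages. Convergence is proved in Section \ref{conv}, together with the assertions on entropy and closed orbits, and mixing in Section \ref{mix}. The conjugacies are built in Sections \ref{consA} and \ref{consS}. Section \ref{last} proves Corollary \ref{finsler} and Theorem \ref{ham}.

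\section{Preliminaries.}\label{prelim}

\subsection{Reeb flows and mixing.}
We write $\dim M=2d+3$, with $d\ge1$, and fix a $\TT^2$-invariant Riemannian metric. The normalized volume of a contact form $\gamma$ is denoted by $\mu_\gamma$, and $\mu=\mu_\alpha$. We put $g_*\gamma=(g^{-1})^*\gamma$, so that $g$ carries the Reeb flow and the volume of $\gamma$ to those of $g_*\gamma$. For every function $k$ there is a unique contact vector field $X$ with $\gamma(X)=k$. We call $k$ its Hamiltonian. It satisfies $L_X\gamma=(R_\gamma k)\gamma$, where $R_\gamma$ is the Reeb field.

By polarization and density, the Reeb flow $\Phi^t$ of $\gamma$ is mixing as soon as
\begin{equation}\label{crit}
\int f\cdot f\circ\Phi^t\,d\mu_\gamma\longrightarrow\Big(\int f\,d\mu_\gamma\Big)^2\qquad(t\to+\infty)
\end{equation}
for all $f$ in a countable $\mathbb Q$-vector space of smooth real functions that is dense in $C^0(M)$.

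\subsection{The periodic approximations.}
Let $a_n$ be the convergent of $a$ with denominator $q_n$, and $\delta_n=a_{n+1}-a_n=\pm1/(q_nq_{n+1})$. Throughout, $n$ is large. Put $I=\alpha(Z)$ and
$$D_n=1+(a_n-a)I,\qquad \alpha_n=\alpha/D_n,\qquad I_n=\alpha_n(Z)=I/D_n,\qquad\mu_n=\mu_{\alpha_n}.$$
The Reeb field of $\alpha_n$ is $R_n=Z_0+a_nZ$. Its flow $K_n^t$ is isometric and has period $q_n$. The flow of $Z$ is written $Z^s$. We have $\alpha_{n+1}=\alpha_n/(1+\delta_nI_n)$. Hence, if $g$ preserves $\alpha_n$,
\begin{equation}\label{push}
g_*\alpha_{n+1}=\frac{\alpha_n}{1+\delta_n\,I_n\circ g^{-1}} .
\end{equation}

\subsection{Orders of magnitude.}
Most of our objects depend on $n$ and on random parameters. All bounds are uniform in these parameters.

\begin{defi}
A sequence of functions or vector fields is \emph{$n$-moderate} if for each $k$ there is $C$ such that its $C^k$ norm is at most $Cq_n^C$. For diffeomorphisms we require this of the inverses too. A sequence is $\Ng n$ if for all $k$ and $j$ its $C^k$ norm is $O(q_n^{-j})$.
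\end{defi}

The first condition in \eqref{arith} says that $\delta_n=\Ng n$. A function that is $\Ng n$ remains so after multiplication by an $n$-moderate function or composition with an $n$-moderate diffeomorphism.

\begin{lemm}\label{pert}
If $\Phi^t$ is the flow of $R_n+Y$ with $Y=\Ng n$, then $K_n^{-t}\Phi^t=\id+\Ng n$ for $|t|\le q_n$. For the $C^0$ estimate along one orbit, it suffices to have the bound on $Y$ along that orbit.
\end{lemm}

\begin{proof}
The isotopy $K_n^{-t}\Phi^t$ is generated by $(K_n^t)^*Y$, and the maps $K_n^t$ are bounded in every $C^k$.
\end{proof}

\subsection{Moving a perturbation into a window.}

\begin{prop}[Localization]\label{loc}
Let $\rho\ge0$ be $n$-moderate, with $\int_0^{q_n}\rho(K_n^tx)\,dt\ge1$ for all $x\in M$. Let $u=\Ng n$. Then there are a contactomorphism $\varphi$, a function $v$ and numbers $\epsilon_n=\Ng n$ such that $\varphi_*(e^u\alpha_n)=e^v\alpha_n$ and:
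\begin{itemize}
\item[(L.1)] $v=\Ng n$ and $\varphi=\id+\Ng n$. If $u$ depends smoothly on parameters, and is $\Ng n$ jointly in the point and the parameters, these bounds hold jointly too.
\item[(L.2)] $v$ vanishes outside the $\epsilon_n$-neighborhood of the support of $\rho$.
\item[(L.3)] $\varphi(x)$ depends on $u$ only through its restriction to the $\epsilon_n$-neighborhood of the $K_n$-orbit of $x$.
\end{itemize}
\end{prop}

\begin{proof}
For $s\in[0,1]$ let $\gamma_s=e^{su}\alpha_n$, with Reeb flow $\Phi_s^t$. Put $\varrho_s(x,t)=\int_0^t\rho(\Phi_s^{t'}x)\,dt'$. By Lemma \ref{pert}, $\varrho_s(x,q_n)\ge3/4$. Fix a smooth function $b$ with $b(0)=1$ and $b=0$ on $[1/2,\infty)$, and let
$$k_s(x)=\int_0^{\infty}u(\Phi_s^tx)\,b(\varrho_s(x,t))\,dt .$$
The integrand vanishes for $t\ge q_n$, so $k_s=\Ng n$. Differentiating along the flow gives
$$u(x)+R_{\gamma_s}k_s(x)=-\rho(x)\int_0^{\infty}u(\Phi_s^tx)\,b'(\varrho_s(x,t))\,dt .$$
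Let $\psi_s$ be the isotopy generated by the contact fields with Hamiltonians $k_s$ relative to $\gamma_s$. Then $\psi_s=\id+\Ng n$ and
$\frac{d}{ds}\psi_s^*\gamma_s=\psi_s^*\big((u+R_{\gamma_s}k_s)\gamma_s\big)$. So we can take
$$\varphi=\psi_1^{-1},\qquad v=\int_0^1(u+R_{\gamma_s}k_s)\circ\psi_s\,ds .$$
This gives (L.1), parameters being treated as variables that the flows leave fixed. Property (L.2) holds because $u+R_{\gamma_s}k_s$ vanishes wherever $\rho$ does. Finally, $\varphi(x)$ is determined by the functions $k_s$ within distance $\Ng n$ of $x$. These involve $u$ only near orbit segments of length $q_n$, which stay within $\Ng n$ of the $K_n$-orbit of $x$. This is (L.3).
\end{proof}

\subsection{Large deviations.}
We use McDiarmid's inequality \cite{McD}. Let $Y$ be a function of finitely many independent random variables, which changes by at most $c_i$ when only the $i$-th variable is changed. Then
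\begin{equation}\label{mcd}
\PP\big(|Y-\EE Y|\ge\varepsilon\big)\le2\exp\Big(-2\varepsilon^2\big/\sum c_i^2\Big).
\end{equation}
We call an event of stage $n$ \emph{very likely} if it fails with probability at most $Ce^{-cq_n^2}$, for fixed constants $C,c>0$. We will use at most $e^{3q_n}$ such events at stage $n$. By the Borel--Cantelli lemma, almost surely they all hold for large $n$.

\section{Boxes, tubes and cells.}\label{boxes}

\subsection{Local coordinates.}
Let $M^\circ$ be the set where $\TT^2$ acts freely. By the principal orbit theorem it is open and of full measure, and $M^\circ/\TT^2$ is connected. For $w=(x_i,y_i)\in\RR^{2d}$ put $\lambda(w)=\frac12\sum(x_i\,dy_i-y_i\,dx_i)$.

\begin{lemm}\label{chart}
Every orbit in $M^\circ$ has an invariant neighborhood with coordinates $(\tau,\theta,I,w)\in\TT^2\times O$, where $O\subset\RR^{2d+1}$ is open, in which
$$Z_0=\partial_\tau,\qquad Z=\partial_\theta,\qquad\alpha=d\tau+I(d\theta-a\,d\tau)+\lambda(w).$$
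\end{lemm}

\begin{proof}
On $M^\circ$ the field $Z$ is not parallel to the Reeb field, so $dI=-\iota_Zd\alpha\ne0$. The Darboux--Carath\'eodory theorem, applied on the local quotient by the Reeb flow, gives functions $\vartheta,w$ with $d\alpha=dI\wedge d\vartheta+d\lambda(w)$. Write $\alpha-I\,d\vartheta-\lambda(w)=d\tau$. In the coordinates $(\tau,\vartheta,I,w)$ the Reeb field is $\partial_\tau$ and $Z=\partial_\vartheta$. Put $\theta=\vartheta+a\tau$, and extend the coordinates by the free action.
\end{proof}

A \emph{box} is a set $\TT^2\times C$ in such a chart, where $C$ is an open cube with sides parallel to the axes and $\overline C\subset O$. At stage $n$ we use the functions
$$\theta_n=\theta-a_n\tau\in\RR/q_n^{-1}\ZZ,\qquad w_n=w/\sqrt{D_n},\qquad p=(I_n,w_n).$$
They satisfy
$$\alpha_n=d\tau+I_n\,d\theta_n+\lambda(w_n).$$
The level sets of $(\theta_n,p)$ are the $K_n$-orbits. The flow $K_{n+1}$ fixes $p$ and turns $\theta_n$ at speed $\delta_n$, so it makes one full turn in time $q_{n+1}$. The \emph{$n$-box} attached to a box is the set $\{p\in C\}$. It tends to the box in measure as $n\to\infty$.

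Let $k(\theta_n,p)$ be compactly supported in an $n$-box, and let $X_k$ be its contact field relative to $\alpha_n$. This field preserves $\alpha_n$ and projects to the Hamiltonian field of $k$ for $dI_n\wedge d\theta_n+d\lambda(w_n)$. Moreover $d\tau(X_k)=k-(I_n\,d\theta_n+\lambda(w_n))(X_k)$. Thus bounds on the projected flow give bounds on the flow itself by one integration.

\subsection{The choice of the boxes.}\label{levels}
Cover $M^\circ$ by boxes $U^0,U^1,\dots$ For $\ell\ge2$ and $0\le i\le\ell$ choose a finite family $\cB^{i,\ell}$ of boxes with disjoint closures, containing $U^i$ and of total measure at least $1-1/\ell$. Let $\ell=\ell(n)$ tend to infinity, let $i(n)$ be the exponent of $2$ in $n$, and put
$$\cB_n=\cB^{\min(i(n),\ell),\,\ell}.$$
Each $U^i$ then belongs to $\cB_n$ for a set of $n$ with bounded gaps. From now on, the $n$-boxes are those attached to $\cB_n$.

A value of $\ell$ comes with finitely many charts and boxes, and with some planar Hamiltonians chosen in Section \ref{consS}. None of these depends on $n$. Our estimates involve countably many constants $C(\ell)$ determined by these data, such as $C^k$ norms, the number of boxes, and the inverses of their sides and mutual distances. By a diagonal argument we let $\ell(n)$ grow so slowly that, for each of these constants, $C(\ell(n))$ and $C(\ell(n+1))$ are at most $q_n$ for large $n$. They therefore do not affect the notions ``moderate'' and ``$\Ng n$''. In particular the $n$-boxes have disjoint closures, and their total measure tends to $1$.

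\subsection{Subdivisions of a box.}
Write $q=q_n$, and let $\|\cdot\|$ be the distance to $0$ in $\RR/q^{-1}\ZZ$.

\begin{defi}
Consider an $n$-box with cube $C$.
\begin{itemize}
\item Divide $C$ into $q^{2d+1}$ equal cubes. A \emph{tube} is the set where $p$ lies in one of them.
\item Divide $[0,1/q]$ into $q^{19}$ arcs of length $q^{-20}$. A \emph{cell}, or $n$-cell, is the set where $p\in C$ and $\theta_n$ lies in one of these arcs.
\item A point of a tube is \emph{$n$-interior} if $\|\theta_n\|\ge3q^{-2}$ and $p$ is at distance at least $2q^{-3}$ from the boundary of its small cube.
\end{itemize}
Two $n$-interior points $x,y$ of $M$ are \emph{$n$-apart} if they lie in distinct tubes, or if
$$|I_n(x)-I_n(y)|\ge 1/q_{n+2}\qquad\text{or}\qquad\|\theta_n(x)-\theta_n(y)\|\ge q^{-3}.$$
\end{defi}

A tube has $\mu_n$-measure at most $q^{-3}$, and a cell at most $q^{-19}$. The measure of the set of $n$-interior points tends to $1$.

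Let $\Sigma_n$ be the union over the $n$-boxes of the sets $\{p\in\overline C,\ \|\theta_n\|\ge q^{-2}\}$. Its complement is the window of stage $n$.

\begin{lemm}\label{window}
There is an $n$-moderate function $\rho_n\ge0$ that vanishes on the $q^{-4}$-neighborhood of $\Sigma_n$ and satisfies $\int_0^{q_{n+1}}\rho_n(K_{n+1}^tx)\,dt\ge1$ for all $x\in M$.
\end{lemm}

\begin{proof}
Enlarge the cubes slightly, keeping the $n$-boxes disjoint. For each cube $C$ let $b_C$ be a cutoff function equal to $1$ near $\overline C$ and supported in the enlarged cube. Let $c$ be a cutoff equal to $0$ for $\|\theta_n\|\le q^{-2}/4$ and to $1$ for $\|\theta_n\|\ge q^{-2}/2$. Put $\rho_n=1-\sum_Cb_C(p)\,c(\theta_n)$. Every $K_{n+1}$-orbit spends at least a proportion $1/(2q)$ of its period in $\{\rho_n=1\}$, and $q_{n+1}\ge2q$.
\end{proof}

\section{The properties of the amplifier $A_n$.}\label{propA}

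The next proposition is proved in Section \ref{consA}. Note the contrast between (A.2) and (A.3): the bound on $A_n$ involves $q_{n+2}$, while the function that enters \eqref{push} is controlled by $q_n$.

\begin{prop}\label{A}
There are random diffeomorphisms $A_n$ preserving $\alpha_n$ such that:
\begin{itemize}
\item[(A.1)] $A_n$ is supported in $\Sigma_n$, preserves each tube, and changes $\theta_n$ by at most $q_n^{-8}$. Its restrictions to the different tubes are independent.
\item[(A.2)] $A_n$ is $(n+2)$-moderate.
\item[(A.3)] $I_n\circ A_n^{-1}$ is $n$-moderate. It equals $I_n$ where $\|\theta_n\|\ge2q_n^{-2}$.
\item[(A.4)] If $x$ and $y$ are $n$-apart, the probability that $A_nx$ and $A_ny$ lie in the same cell is at most $q_n^{-2}$.
\end{itemize}
\end{prop}

\section{The properties of the shuffles $S_n$ and $T_n$.}\label{propS}

The map $S_n$ spreads a point over its cell, and $T_n$ spreads a cell over its box. Both are built in Section \ref{consS}.

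\begin{prop}\label{S}
Each cell $Q$ contains a compact $K_n$-invariant set $Q^\circ$, its \emph{core}, on which $\|\theta_n\|\ge3q_n^{-2}$. The total measure of the cores tends to $1$. There are random diffeomorphisms $S_n$ preserving $\alpha_n$ such that:
\begin{itemize}
\item[(S.1)] $S_n$ preserves each cell $Q$, and $S_n|_Q$ depends only on a parameter $(\iota_Q,\sigma_Q)$. These parameters are independent, each being uniformly distributed in the product of a finite set and $(0,1)^{2d+3}$. The map $S_n$ is $n$-moderate, jointly in the point and $\sigma_Q$.
\item[(S.2)] Let $x\in Q^\circ$. The law of $S_nx$ is within $o(1)$, in total variation and uniformly in $x$, of the normalized restriction of $\mu_n$ to $Q$. The point $S_nx$ is at distance at least $q_n^{-22}$ from $\partial Q$. For fixed $\iota_Q$, the map $\sigma_Q\mapsto S_nx$ is injective and its differential has an inverse of norm at most $q_n^C$.
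\item[(S.3)] If $x\in Q^\circ$, $|s|\le1/(2q_n)$, and $Z^sx$ is within distance $q_n^{-30}$ of $Q^\circ$, then
$$|I_n(S_nZ^sx)-I_n(S_nx)|\ge q_n|s| .$$
\end{itemize}
\end{prop}

\begin{prop}\label{T}
There are random diffeomorphisms $T_n$ preserving $\alpha_n$ such that:
\begin{itemize}
\item[(T.1)] $T_n$ is $n$-moderate and preserves each $\TT^2$-orbit.
\item[(T.2)] For each measurable $F$ with $|F|\le1$, the following is very likely. For every cell $Q$, the $\mu_n$-average of $F\circ T_n$ over $Q$ is within $O(1/q_n)$ of the $\mu_n$-average of $F$ over the $n$-box containing $Q$.
\end{itemize}
\end{prop}

We take all the $A_n,S_n,T_n$ independent, for $n\ge n_0$ with $n_0$ large. By \eqref{push},
$$(T_nS_nA_n)_*\alpha_{n+1}=e^{u_n}\alpha_n,\qquad u_n=-\log\big(1+\delta_n\,I_n\circ A_n^{-1}\circ(T_nS_n)^{-1}\big).$$
By (A.3), (S.1) and (T.1), $u_n=\Ng n$. Apply Proposition \ref{loc} to $u_n$, with the function $\rho_{n-1}$ of Lemma \ref{window}, and let $\varphi_n,v_n$ be the result. Define
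$$H_n=\varphi_nT_nS_n,\qquad G_n=H_nA_n,\qquad h_n=G_{n_0}\cdots G_{n-1}.$$
The map $H_n$ is $n$-moderate, $G_n$ is $(n+2)$-moderate, and
\begin{equation}\label{stage}
(G_n)_*\alpha_{n+1}=e^{v_n}\alpha_n,\qquad v_n=\Ng n,\qquad v_n=0\ \text{ on }\Sigma_{n-1}.
\end{equation}
Observe that $G_n$ and $v_n$ depend only on the random choices of stage $n$. The next two sections prove the following form of Theorem \ref{main}.

\begin{theo}
The forms $(h_n)_*\alpha_n$ converge in $C^\infty$ to a contact form $\beta$. Almost surely, $\beta$ and $h_n$ satisfy the conclusions of Theorem \ref{main}.
\end{theo}

\section{Proof of convergence.}\label{conv}

\subsection{The limit forms.}
Iterating \eqref{stage}, we get for $m\ge n$
$$(G_n\cdots G_m)_*\alpha_{m+1}=\exp\Big(\sum_{j=n}^m v_j\circ(G_n\cdots G_{j-1})^{-1}\Big)\alpha_n .$$
Since $v_j$ vanishes on the support of $A_{j-1}$, we have $v_j\circ A_{j-1}^{-1}=v_j$. For $j>n$ the term of index $j$ is therefore
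$$v_j\circ H_{j-1}^{-1}\circ G_{j-2}^{-1}\circ\dots\circ G_n^{-1}.$$
Composition with $G_i^{-1}$ multiplies the $C^k$ norm of a function by at most $Cq_{i+2}^C$, where $C$ depends on $k$. As $q_{i+1}\ge q_i^2$, the product of these factors over $i\le j-2$ is at most $C'q_j^{C'}$. Hence the term of index $j$ is $\Ng j$, uniformly in $n$. It remains so after a further composition with $A_{n-1}^{-1}$: for $j=n$ nothing changes, and for $j>n$ we use (A.2).

The series thus converges in $C^\infty$ to a function $V_n$ with
\begin{equation}\label{V}
V_n=v_n+\Ng{n+1},\qquad V_{n+1}\circ A_{n}^{-1}=\Ng{n+1}.
\end{equation}
Put $\beta_n=e^{V_n}\alpha_n$ and $\beta=\beta_{n_0}$. Then $(G_n)_*\beta_{n+1}=\beta_n$, so $h_n^*\beta=\beta_n\to\alpha$. This proves (ii).

We also need the intermediate forms $\beta_n'=(A_n)_*\beta_{n+1}$, which satisfy $(H_n)_*\beta_n'=\beta_n$. By \eqref{push} and \eqref{V},
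\begin{equation}\label{prime}
\beta_n'=e^{\Ng{n+1}}\,\frac{\alpha_n}{1+\delta_n\,I_n\circ A_n^{-1}} .
\end{equation}
We denote by $\Phi,\Phi_n,\Psi_n$ the Reeb flows of $\beta,\beta_n,\beta_n'$. The densities of $\mu_n$, $\mu_{\beta_n}$ and $\mu_{\beta'_n}$ with respect to $\mu$ tend uniformly to $1$.

\subsection{Entropy and closed orbits.}
The generator of $\Phi_n$ tends in $C^1$ to the Killing field $R=Z_0+aZ$. So $\|D\Phi_n^1\|\to1$, and the topological entropy of $\Phi_n$ tends to $0$. Since $\Phi$ is conjugate to every $\Phi_n$, its entropy is $0$.

As $a$ is irrational, the closed orbits of $R$ are the one-dimensional $\TT^2$-orbits. Suppose that there are finitely many. We claim that they are nondegenerate, together with all their iterates. Let $x$ have period $t>0$. The element $g=\exp(tR)$ of $\TT^2$ fixes $x$ and has infinite order, so the closed group it generates contains a circle. A nonzero vector of $\ker\alpha_x$ fixed by $Dg$ would be fixed by this circle. The geodesic in that direction would then meet infinitely many one-dimensional orbits. This proves the claim.

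Consequently, if $t$ is not a period of $R$, every vector field sufficiently $C^1$-close to $R$ has as many simple closed orbits of period at most $t$ as $R$ has. This applies to $\Phi_n$ for large $n$, hence to $\Phi$. Letting $t\to\infty$, we see that $\alpha$ and $\beta$ have the same number of simple closed orbits.

\section{Proof of mixing.}\label{mix}

Fix a smooth real function $f$ with $|f|\le1$. It suffices to show that \eqref{crit} holds almost surely for $f$ and $\beta$. Put
$$\bar f=\int f\,d\mu_\beta,\qquad F_n=f\circ h_n,\qquad B_n=\Pi_nF_n .$$
Here $\Pi_n$ is the orthogonal projection of $L^2(\mu)$ onto the functions that are constant on each $n$-box and on the complement of their union.

Step 1 treats pairs of points in distinct cells. Step 2 is a deterministic statement about pairs in the same cell. Step 3 combines them. We will use constantly that \emph{$F_n$ depends only on the stages before $n$, that $\beta_{n+1}$ depends only on the stages after $n$, and that $\beta'_n$ depends only on the latter and on $A_n$}.

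\subsection{Step 1. Points in distinct cells.}

\begin{lemm}\label{decor}
There are numbers $\varepsilon_n\to0$ with the following property. Fix all the random choices except $S_n$ and $T_n$. Let $\chi$ be a measurable function with $|\chi|\le1$. Let $\nu$ be a measure on $M\times M$, with both marginals at most $2\mu$, carried by pairs of points in the cores of distinct $n$-cells. Then each of the following is very likely:
\begin{align}
\Big|\int\chi\,(F_n\circ H_n-B_n)\,d\mu\Big|&\le\varepsilon_n,\label{one}\\
\Big|\int\big(F_n(H_nx)F_n(H_ny)-B_n(x)B_n(y)\big)\,d\nu(x,y)\Big|&\le\varepsilon_n .\label{two}
\end{align}
\end{lemm}

\begin{proof}
Fix $T_n$ such that the conclusion of (T.2) holds for $F_n$, and let $x\in Q^\circ$. The map $\varphi_n$ cannot be ignored, since it depends on $S_n$ and we have no useful bound on the oscillation of $F_n$.

We first note that $H_nx$ depends only on $(\iota_Q,\sigma_Q)$. By (S.2) and (T.1), the $\epsilon_n$-neighborhood of the $K_n$-orbit of $T_nS_nx$ lies in $T_nQ$. On this set $u_n$ depends only on $S_n|_Q$, so (L.3) applies.

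Next fix $\iota_Q$, and consider the two maps of $\sigma_Q\in(0,1)^{2d+3}$
$$\Theta(\sigma_Q)=S_nx,\qquad\Theta'(\sigma_Q)=T_n^{-1}\varphi_nT_nS_nx .$$
By (L.1) they are $\Ng n$-close in $C^1$. By (S.1), (S.2) and the inverse function theorem, on the cube $[q_n^{-1},1-q_n^{-1}]^{2d+3}$ we can write $\Theta'=\Theta\circ g$, where $g$ is $\Ng n$-close to the identity in $C^1$. Such a map is injective on this cube and has Jacobian $1+o(1)$. So the laws of $\Theta$ and $\Theta'$ differ by $o(1)$ in total variation. With (S.2) and (T.2), this gives
$$\EE\,F_n(H_nx)=\frac1{\mu_n(Q)}\int_QF_n\circ T_n\,d\mu_n+o(1)=B_n(x)+o(1),$$
uniformly in $x$.

If $x,y$ lie in the cores of distinct cells, then $H_nx$ and $H_ny$ are independent. Hence the integral in \eqref{two} has expectation $o(1)$. Changing the parameter of one cell $Q$ changes it by at most $8\mu(Q)$, and $\sum_Q\mu(Q)^2\le2q_n^{-19}$. We conclude by \eqref{mcd} with $\varepsilon=1/q_n$. The same argument proves \eqref{one}, after discarding the complement of the cores, which has measure $o(1)$.
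\end{proof}

\begin{lemm}\label{const}
Almost surely, $B_n\to\bar f$ in $L^2(\mu)$.
\end{lemm}

\begin{proof}
Let $\chi$ be one of the at most $2^{q_n+1}$ functions with values $\pm1$ in the range of $\Pi_{n+1}$. We have $F_{n+1}=F_n\circ H_n\circ A_n$, and $A_n$ preserves $\mu_n$ and $B_n$. So \eqref{one}, applied to $\chi\circ A_n^{-1}$, gives almost surely $\int\chi\,(F_{n+1}-B_n)\,d\mu=o(1)$, uniformly in $\chi$. Thus $B_{n+1}-\Pi_{n+1}B_n$ tends to $0$ in $L^1$, and also in $L^2$ since it is bounded. With $b_n=\|B_n-\bar f\|_{L^2}$, we get
$$b_{n+1}^2=b_n^2-\|B_{n+1}-B_n\|_{L^2}^2+o(1).$$

Choose $n_k$ such that $b_{n_k}\to\limsup b_n$. The last identity shows, by induction on $j$, that $b_{n_k-j}\to\limsup b_n$ and $\|B_{n_k-j}-B_{n_k}\|_{L^2}\to0$ for each fixed $j$. Each box $U^i$ belongs to $\cB_n$ with bounded gaps. So, after passing to a subsequence, $B_{n_k}$ tends to a constant in $L^2(U^i)$ for every $i$. These constants agree for overlapping boxes. They are therefore all equal, because $M^\circ/\TT^2$ is connected. Hence $B_{n_k}$ tends to a constant in $L^2(\mu)$.

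Finally $\int B_n\,d\mu=\int F_n\,d\mu_{\beta_n}+o(1)=\bar f+o(1)$. So the constant is $\bar f$, and $\limsup b_n=0$.
\end{proof}

\subsection{Step 2. Points in the same cell.}

\begin{prop}\label{drift}
For large $n$ the following holds, whatever the random choices. Let $q_{n+1}/2\le t\le q_{n+2}/2$. Suppose that $x$ and $y=\Psi_{n+1}^tx$ lie in the core of the same $(n+1)$-cell, and that $X=H_{n+1}x$ and $Y=H_{n+1}y$ are $n$-interior. Then $X$ and $Y$ are $n$-apart.
\end{prop}

\begin{proof}
We first locate the orbit of $x$. We have $A_{n+1}^{-1}y=\Phi_{n+2}^tA_{n+1}^{-1}x$. By \eqref{V}, Lemma \ref{pert} and (A.1),
$$\theta_{n+1}(y)-\theta_{n+1}(x)=t\delta_{n+1}+O(q_{n+1}^{-8})\mod q_{n+1}^{-1}.$$
Since $|t\delta_{n+1}|\le1/(2q_{n+1})$ and $x,y$ lie in the same cell, $t\delta_{n+1}=O(q_{n+1}^{-8})$. So the points $K_{n+2}^{t'}x$, $0\le t'\le2t$, satisfy $\|\theta_{n+1}\|\ge\frac52q_{n+1}^{-2}$. In the $q_{n+1}^{-4}$-neighborhood of this segment, (A.3) and \eqref{prime} give $\beta'_{n+1}=e^{\Ng{n+2}}\alpha_{n+2}$. By Lemma \ref{pert},
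\begin{equation}\label{follow}
\operatorname{dist}\big(\Psi_{n+1}^{t'}x,K_{n+2}^{t'}x\big)=\Ng{n+2}\qquad(0\le t'\le2t).
\end{equation}

Write $t=jq_{n+1}+s$, with $j\ge1$ an integer and $|s|\le q_{n+1}/2$. Then $jq_{n+1}\le2t$. Put
$$\zeta=jq_{n+1}\delta_{n+1}=\pm j/q_{n+2},\qquad Y'=\Phi_{n+1}^{jq_{n+1}}X .$$
We have $K_{n+2}^{jq_{n+1}}=Z^\zeta$ and $K_{n+2}^t=K_{n+1}^sZ^{\zeta+s\delta_{n+1}}$. By \eqref{follow}, $Y'$ is within $\Ng{n+2}$ of $H_{n+1}Z^\zeta x$. As $|\zeta|\ge1/q_{n+2}$ and $H_{n+1}$ is $(n+1)$-moderate,
\begin{equation}\label{upper}
\operatorname{dist}(X,Y')\le q_{n+1}^C|\zeta| .
\end{equation}

Also by \eqref{follow}, $Z^\zeta x$ is within $\Ng{n+1}$ of the $K_{n+1}$-orbit of $y$, which lies in the core containing $x$. By (S.3) and (T.1), the values of $I_{n+1}$ at $T_{n+1}S_{n+1}Z^\zeta x$ and at $T_{n+1}S_{n+1}x$ differ by at least $q_{n+1}|\zeta|$. These two points are at distance at most $q_{n+1}^C|\zeta|$, and $I_{n+1}\circ\varphi_{n+1}-I_{n+1}$ has gradient $\Ng{n+1}$. So applying $\varphi_{n+1}$ changes this difference by $o(|\zeta|)$. Since $I_n$ is a function of $I_{n+1}$ with derivative $1+o(1)$, we obtain
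\begin{equation}\label{lower}
|I_n(Y')-I_n(X)|\ge2|\zeta| .
\end{equation}

Assume now that $X$ and $Y$ are not $n$-apart. Then $|I_n(Y)-I_n(X)|<|\zeta|$, and \eqref{lower} gives
\begin{equation}\label{back}
|I_n(Y)-I_n(Y')|\ge|\zeta|\ge1/q_{n+2}.
\end{equation}
But $Y=\Phi_{n+1}^sY'$ is within $\Ng{n+1}$ of $K_{n+1}^sY'$, and $K_{n+1}$ preserves $I_n$. Hence $\zeta=\Ng{n+1}$, and $\operatorname{dist}(X,Y')=\Ng{n+1}$ by \eqref{upper}. The orbit segment of $\Phi_{n+1}$ from $Y'$ to $Y$ therefore stays within $\Ng{n+1}$ of the orbit segment of $K_{n+1}$ from $X$ to $K_{n+1}^sX$.

Along the latter segment $p$ is constant and $\theta_n$ changes by $s\delta_n$, where $|s\delta_n|\le1/(2q_n)$. Since $\|\theta_n(Y)-\theta_n(X)\|<q_n^{-3}$, we get $|s\delta_n|\le2q_n^{-3}$. As $X$ is $n$-interior, the segment from $Y'$ to $Y$ lies in the interior of $\Sigma_n$. There $v_{n+1}=0$, so by \eqref{V} the generator of $\Phi_{n+1}$ is $R_{n+1}+\Ng{n+2}$. It follows that $I_n(Y)-I_n(Y')=\Ng{n+2}$, which contradicts \eqref{back}.
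\end{proof}

\subsection{Step 3. Combining stages $n$ and $n+1$.}
The correlation in \eqref{crit} is a Lipschitz function of $t$. So it is enough to estimate it on the sets
$$\cT_n=[q_{n+1}/2,\;q_{n+2}/2]\cap n^{-1}\ZZ ,$$
which have at most $ne^{q_n}$ elements by \eqref{arith}.

For $z\in M$ put $z_n=(h_nH_n)^{-1}z$. The map $z\mapsto z_n$ carries $(\Phi,\mu_\beta)$ to $(\Psi_n,\mu_{\beta_n'})$, and $z_n=A_nH_{n+1}z_{n+1}$. Let $E_n(t)$ be the set of $z$ such that $z_n$ and $\Psi_n^tz_n$ lie in the cores of distinct $n$-cells.

\begin{lemm}\label{cover}
Almost surely, $\min_{t\in\cT_n}\mu_\beta\big(E_n(t)\cup E_{n+1}(t)\big)\to1$.
\end{lemm}

\begin{proof}
Fix $t\in\cT_n$ and the stages after $n$. Let $W$ be the set of $X$ such that $X$ and $\Phi_{n+1}^tX$ are $n$-apart but are sent by $A_n$ into the same $n$-cell. By (A.4), $\EE\,\mu_{\beta_{n+1}}(W)\le q_n^{-2}$. Changing $A_n$ on one tube changes $\mu_{\beta_{n+1}}(W)$ by at most four times the $\mu_n$-measure of the tube. The squares of these numbers add up to at most $16q_n^{-3}$. By \eqref{mcd}, it is very likely that $\mu_{\beta_{n+1}}(W)\le2q_n^{-1/2}$.

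Given $z$, put $x=z_{n+1}$, $y=\Psi_{n+1}^tx$, $X=H_{n+1}x$ and $Y=H_{n+1}y=\Phi^t_{n+1}X$. Then $A_nX=z_n$ and $A_nY=\Psi_n^tz_n$. When $z$ has law $\mu_\beta$, each of these six points has a law at most $2\mu$. So outside a set of measure $o(1)$, the points $x,y$ lie in $(n+1)$-cores, $X,Y$ are $n$-interior, and $A_nX,A_nY$ lie in $n$-cores. If such a point $z$ is not in $E_{n+1}(t)$, then $X$ and $Y$ are $n$-apart by Proposition \ref{drift}. If it is not in $E_n(t)$ either, then $X\in W$.
\end{proof}

Let $t\in\cT_n$. Let $\nu'$ be the image of $\mu_\beta|_{E_{n+1}(t)}$ under $z\mapsto(z_{n+1},\Psi_{n+1}^tz_{n+1})$. It is determined by $\beta'_{n+1}$, so it does not depend on $S_{n+1},T_{n+1}$. Let $\nu$ be the image of $\mu_\beta|_{E_n(t)\setminus E_{n+1}(t)}$ under $z\mapsto(z_n,\Psi_n^tz_n)$. Since $z_{n+1}=(A_nH_{n+1})^{-1}z_n$, it is determined by $A_n$ and the later stages, so it does not depend on $S_n,T_n$.

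We may therefore apply \eqref{two} to $\nu'$ at stage $n+1$ and to $\nu$ at stage $n$. With Lemma \ref{cover} we get, almost surely and uniformly in $t\in\cT_n$,
$$\int f\cdot f\circ\Phi^t\,d\mu_\beta=\int B_{n+1}(x)B_{n+1}(y)\,d\nu'+\int B_n(x)B_n(y)\,d\nu+o(1).$$
The marginals of $\nu$ and $\nu'$ are at most $2\mu$, and their masses add up to $1-o(1)$. By Lemma \ref{const} the right side tends to $\bar f^2$. This proves (i). \qed

\section{Construction of $A_n$.}\label{consA}

In this section and the next we write $q,\theta,I,w$ for $q_n,\theta_n,I_n,w_n$.

\subsection{The shears.}
Put $r=q^{-10}$ and $m=\lceil\log_2q_{n+2}\rceil+1$. By \eqref{arith}, $m\le2q$. For $1\le j\le m$ let $c_j(\theta)$ be a cutoff function with
$$c_j=0\ \text{ if }\|\theta\|\le q^{-2}+2jq^{-5},\qquad c_j=1\ \text{ if }\|\theta\|\ge q^{-2}+(2j+1)q^{-5}.$$
For each tube let $e(p)$ be a cutoff compactly supported in its small cube, and equal to $1$ at distance at least $q^{-3}$ from the boundary. We choose these functions with derivatives of order $k$ bounded by $C_kq^{5k}$.

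For each tube and each $j$ choose independently $\xi=(\xi_0,\xi')$ uniform in $[1,2]\times[1,2]^{2d}$ and $\phi$ uniform in $[0,2\pi]$. On that tube let
$$k_j=Lr^2\,c_j(\theta)\,e(p)\cos\big(\langle\xi,p\rangle/r+\phi\big).$$
The constant $L$, fixed below, depends only on $d$. Let $P_j$ be the time-one map of $X_{k_j}$, and define
$$A_n=P_m\circ\dots\circ P_1 .$$

\subsection{Checking (A.1), (A.2) and (A.3).}
In the variables $(\theta,p)/r$, the projected field of $k_j$ and each of its derivatives are bounded independently of $n$. So $P_j$ is $n$-moderate and moves $(\theta,p)$ by $O(r)$. The total displacement is $O(mr)$, which is less than $q^{-8}$. This gives (A.1).

In the same variables, the projection of $A_n$ is the time-$m$ map of a time-dependent field with bounded derivatives. By Gronwall's inequality its derivatives of order $k$, and those of its inverse, are at most $C_ke^{C_km}$. This is bounded by a power of $q_{n+2}$, which proves (A.2).

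For (A.3) write $A_n^{-1}=P_1^{-1}\circ\dots\circ P_m^{-1}$, and follow a small neighborhood of a point through these maps. The zones where the different $c_j$ vary are $q^{-5}$ apart, so the neighborhood meets at most one of them. Hence there is an index $j$ such that, along the way, $c_i\equiv0$ for $i>j$ and $c_i\equiv1$ for $i<j$. The maps $P_i^{-1}$ with $i>j$ act there as the identity. Those with $i<j$ preserve $I$, because $k_i$ does not depend on $\theta$ there. Thus, locally,
$$I\circ A_n^{-1}=I\circ P_j^{-1},$$
which is $n$-moderate. If $\|\theta\|\ge2q^{-2}$, all the $c_i$ equal $1$ along the way, and $I\circ A_n^{-1}=I$.

\subsection{Checking (A.4).}
An $n$-interior point stays in the region where all the cutoffs equal $1$. There $\langle\xi,p\rangle$ is conserved by the flow of $k_j$, and $P_j$ is the shear
\begin{equation}\label{shear}
(\theta,I,w)\longmapsto(\theta,I,w)-Lr\sin\big(\langle\xi,p\rangle/r+\phi\big)\,(\xi_0,0,J\xi'),
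\end{equation}
where $J$ is the standard complex structure of $\RR^{2d}$.

\begin{lemm}\label{moment}
There is $C_1=C_1(d)$ such that for all $p\ne p'$ and every measurable real function $b(\xi)$,
$$\EE\Big|b(\xi)+\sin\Big(\frac{\langle\xi,p\rangle}r+\phi\Big)-\sin\Big(\frac{\langle\xi,p'\rangle}r+\phi\Big)\Big|^{-1/4}\le C_1\Big(1+\Big(\frac r{|p-p'|}\Big)^{1/4}\Big).$$
\end{lemm}

\begin{proof}
The difference of the sines is $2\sin(\langle\xi,p-p'\rangle/2r)\cos(\phi+\phi')$, where $\phi'$ does not depend on $\phi$. The probability that $\cos\phi$ lies in a given interval of length $\varepsilon$ is $O(\sqrt\varepsilon)$. So the average over $\phi$ is at most $C|\sin(\langle\xi,p-p'\rangle/2r)|^{-1/4}$. Now average over the coordinate of $\xi$ that corresponds to the largest coordinate of $p-p'$. The mean of $|\sin|^{-1/4}$ over any interval of length $l$ is at most $C(1+l^{-1/4})$, and the lemma follows.
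\end{proof}

Fix $L=(2C_1)^4$, and let $x,y$ be $n$-apart. There are three cases.

Suppose that they lie in distinct tubes. Fix all the parameters except the last phase $\phi$ of the tube of $x$. By \eqref{shear}, the probability that $\theta(A_nx)$ lies in a given arc of length $q^{-20}=r^2$ is $O(\sqrt r)$, which is less than $q^{-2}$.

Suppose that they lie in the same tube and $\|\theta(x)-\theta(y)\|\ge q^{-3}$. Then their images are never in the same cell, by (A.1).

Suppose finally that they lie in the same tube and $|I(x)-I(y)|\ge1/q_{n+2}$. Let $\Delta_j$ be the difference of their $p$-coordinates after $j$ shears. It is never zero, since the shears preserve $I$. Put $M_j=\EE(r/|\Delta_j|)^{1/4}$. Project $\Delta_j$ on the direction of the vector $J\xi'$ of the $j$-th shear. As $|J\xi'|\ge1$, formula \eqref{shear} and Lemma \ref{moment} give
$$M_j\le\tfrac12(1+M_{j-1}).$$
This is where $d\ge1$ is essential. Since $M_0\le q_{n+2}\le2^{m-1}$, we get $M_{m-1}\le2$.

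For the last shear we make the same computation in the $\theta$ direction, using $\xi_0\ge1$. View $\theta$ as a number in $(0,1/q)$, and let $\Delta=\theta(A_nx)-\theta(A_ny)$. Then $\EE(r/|\Delta|)^{1/4}\le\frac12(1+M_{m-1})\le2$. By Markov's inequality,
$$\PP(|\Delta|\le r^2)\le2r^{1/4}\le q^{-2}.$$
This proves (A.4). \qed

\section{Construction of $S_n$ and $T_n$.}\label{consS}

\subsection{A shuffle of the square.}
The objects of this subsection depend only on $\ell$. Put $\kappa=1/(\ell+3)$. Divide $[\kappa,(\ell+1)\kappa)^2$ into $\ell^2$ squares of side $\kappa$, and identify it with the torus $\RR^2/(\ell\kappa\ZZ)^2$. Let $D\subset D^+$ be the unions of the concentric closed squares of sides $(1-1/\ell)\kappa$ and $(1-1/(2\ell))\kappa$ respectively. The area of $D$ tends to $1$ as $\ell\to\infty$.

For $\iota\in(\ZZ/\ell\ZZ)^2$, consider the quarter turn of this torus about the center of the big square, followed by the translation by $\kappa\iota$. It permutes the components of $D^+$ by rigid motions. Its restriction to $D^+$ extends to a compactly supported Hamiltonian diffeomorphism $\pi_\iota$ of $(0,1)^2$. Indeed, extend it to a compactly supported diffeomorphism, and correct the area form on the connected complement of $D^+$ by Moser's theorem \cite{Mo}. A compactly supported area preserving diffeomorphism of the open square is Hamiltonian, by \cite{Sm} and \cite{Mo}.

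For $\sigma\in[0,1]^2$, follow $\pi_\iota$ by the time-one map of a cut-off linear Hamiltonian that translates $[\kappa,(\ell+1)\kappa]^2$ by $\kappa\sigma$. The resulting map $\psi_{\iota,\sigma}$ is generated by a compactly supported Hamiltonian $g_s$, $0\le s\le1$, depending smoothly on $\sigma$. It sends $D^+$ into $[\kappa,1-\kappa]^2$ and has the following two properties.
\begin{itemize}
\item[(a)] If $z\in D$ and $(\iota,\sigma)$ is uniformly distributed, then $\psi_{\iota,\sigma}(z)=\pi_\iota(z)+\kappa\sigma$ is uniformly distributed on a square of side $\ell\kappa$.
\item[(b)] If $z$ and $z+(\varepsilon,0)$ belong to $D^+$, the second coordinates of their images differ by at least $\kappa|\varepsilon|/(2\ell)$.
\end{itemize}
For (b), note that this difference is $\pm\varepsilon$ modulo $\ell\kappa$, and that $|\varepsilon|\le\ell\kappa-\kappa/(2\ell)$.

We also need a cutoff function $c$, compactly supported in $(0,1)^2$ and equal to $1$ near $[\kappa,1-\kappa]^2$. We take it to be a function of $(x-\frac12)^{2k}+(y-\frac12)^{2k}$, with $k$ large. The support of $dc$ then lies in an annulus with action-angle coordinates, in which the Hamiltonian flow of $c$ is a twist. Hence \emph{every derivative of this flow grows at most polynomially in time}.

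\subsection{The map $S_n$.}
A cell $Q$ projects to a product of $d+1$ rectangles, one in the $(\theta,I)$-plane and one in each symplectic coordinate plane of $w$. Rescale them to unit squares, with coordinates $z_0,\dots,z_d$. The first coordinate of $z_0$ corresponds to $\theta$ and the second to $I$. The symplectic form becomes $\sum e_i\,\omega_i$, where $\omega_i$ is the standard area form in $z_i$ and the constants $e_i$ satisfy $q^{-21}\le|e_i|\le q$.

If $\|\theta\|\ge3q^{-2}$ on $Q$, let $Q^\circ$ be the set where all the $z_i$ lie in $D$. Otherwise let $Q^\circ$ be empty. The total measure of the cores tends to $1$.

The parameter of $Q$ consists of $d+1$ pairs $(\iota_i,\sigma_i)$ as above and a number $\sigma_*\in(0,1)$. Let $g_s^i$ generate $\psi_{\iota_i,\sigma_i}$. On $Q$ we define $S_n$ by applying successively the time-one maps of
$$e_i\,g_s^i(z_i)\prod_{j\ne i}c(z_j)\quad(i=0,\dots,d),\qquad\text{and then of}\qquad q\sigma_*\prod_jc(z_j).$$
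Outside the cells $S_n$ is the identity.

\subsection{Checking the properties of Proposition \ref{S}.}
Under the $i$-th of the first $d+1$ flows, the functions $c(z_j)$ with $j\ne i$ are conserved. So $z_i$ follows the flow of $b\,g^i_s$, where $b=\prod_{j\ne i}c(z_j)\in[0,1]$. These flows form a compact family that depends only on $\ell$. Each other $z_j$ moves along the flow of $c$ for the time
$$\frac{e_i}{e_j}\prod_{l\ne i,j}c(z_l)\int_0^1g_s^i(z_i(s))\,ds ,$$
which is an $n$-moderate function of the initial point and of $\sigma_i$. By the polynomial growth of the flow of $c$, the time-one map has moderate derivatives. The same reasoning applies to its inverse and to the last Hamiltonian. This proves (S.1).

If all the $z_i$ lie in $D^+$, the first $d+1$ maps replace each $z_i$ by $\psi_{\iota_i,\sigma_i}(z_i)$, and the last one acts as $K_n^{q\sigma_*}$. So for $x\in Q^\circ$ and fixed $\iota_i$, the projection of $S_nx$ is an invertible affine function of the $\sigma_i$, with values in $[\kappa,1-\kappa]^{2d+2}$. As $\sigma_*$ varies, the point runs once around its $K_n$-orbit at constant speed. Together with (a), this gives (S.2).

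In the situation of (S.3), the $z_0$-coordinates of $x$ and $Z^sx$ lie in $D^+$ and differ by $(q^{20}s,0)$. Their other coordinates $z_i$ agree. By (b), the values of $I$ at the two images differ by at least $q^{20}|s|/C(\ell)\ge q|s|$. \qed

\subsection{The map $T_n$.}
Divide the real line into intervals $J_i$ of length $q^{-5}$. Let $b_i$ be a cutoff function compactly supported in $J_i$, equal to $1$ outside a proportion $1/q$ of $J_i$, and with moderate derivatives. Choose $(s_i,s_i')$ independent and uniform in $[0,1]^2$, and put
$$k(I)=\sum_ib_i(I)\,(s_i+s_i'I).$$
The contact field of this Hamiltonian relative to $\alpha_n$ is $(k(I)-Ik'(I))R_n+k'(I)Z$. Its time-one map $T_n$ preserves $\alpha_n$ and satisfies (T.1). Where $b_i(I)=1$, it acts by a uniformly distributed element of $\TT^2$.

Let $Q$ be a cell in the $n$-box $U$. The coordinate $p$ has the same distribution on $Q$ as on $U$. So the average of $F\circ T_n$ over $Q$ has expectation equal to the average of $F$ over $U$, up to $O(1/q)$. Each pair $(s_i,s_i')$ affects a proportion at most $q^{-4}$ of $Q$. By \eqref{mcd}, a deviation of $1/q$ has probability at most $2e^{-q^2/2}$. There are at most $q^{20}$ cells, and (T.2) follows. The proof of Theorem \ref{main} is complete. \qed

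\section{Finsler metrics and Hamiltonian diffeomorphisms.}\label{last}

\subsection{Proof of Corollary \ref{finsler}.}
Let $\bar\alpha$ be a contact form whose Reeb field $Z_0$ has period $1$. Let $Z$ generate a circle action preserving $\bar\alpha$, such that the resulting $\TT^2$-action is effective. For small $a\in\cY$, the form $\alpha=\bar\alpha/(1+a\bar\alpha(Z))$ is close to $\bar\alpha$ and has Reeb field $Z_0+aZ$. By Theorem \ref{main}, $\bar\alpha$ is a $C^\infty$ limit of forms $e^u\bar\alpha$ whose flows are mixing with zero entropy. If there are finitely many one-dimensional $\TT^2$-orbits, these flows have exactly that many simple closed orbits.

For (a), take a multiple of the canonical form on the unit cotangent bundle of the round $S^n$. Let $Z$ be the lift of the circle action that rotates $m=\lfloor(n+1)/2\rfloor\ge2$ orthogonal planes of $\RR^{n+1}$ with weights $1,\dots,m$. The $\TT^2$-action is effective, since none of these rotations is $-\id$. Its one-dimensional orbits are the oriented great circles invariant under the rotations. As the weights are distinct, there are $2m$ of them. For small $u$, the form $e^u\bar\alpha$ corresponds to a fiberwise strictly convex hypersurface of $T^*S^n$, that is, to a Finsler metric. Its Reeb flow is the geodesic flow up to a constant rescaling of time, and its normalized volume is the Liouville measure.

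For (b), take the Hopf flow on $S^{2n-1}\subset\mathbb C^n$ and the diagonal action with weights $0,1,\dots,n-1$. The one-dimensional orbits are the $n$ coordinate circles. The form $e^u\bar\alpha$ corresponds to the radial graph of $e^{u/2}$, which is strictly convex for small $u$. \qed

\subsection{Proof of Theorem \ref{ham}.}
Let $\dim N=2d+2$ and $M=(\RR/\ZZ)\times N$, with first coordinate $\tau$. For a function $k$ on $M$, let $X_k$ be the field tangent to the slices $\{\tau\}\times N$ and defined on each of them by $\iota_{X_k}\omega=-dk$. Let $Z=X_I$ generate the circle action, and put $Z_0=\partial_\tau$ and $R_n=Z_0+a_nZ$.

We repeat the construction with the following substitutions. The form $e^u\alpha_n$ and its Reeb field are replaced by the field $R_n+X_u$. Contactomorphisms are replaced by time-one maps of time-dependent fields $X_k$, and preserving $\alpha_n$ by preserving $R_n$. Such a map $g$ preserves each slice and satisfies $g_*X_k=X_{k\circ g^{-1}}$. Hence
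$$g_*R_{n+1}=R_n+X_v\quad\Longrightarrow\quad g_*(R_{n+1}+X_u)=R_n+X_{v+u\circ g^{-1}},$$
which is the composition rule used in Section \ref{conv}. If $g$ preserves $R_n$, then \eqref{push} becomes $g_*R_{n+1}=R_n+X_u$ with $u=\delta_nI\circ g^{-1}$.

In Proposition \ref{loc}, define $k_s$ by the same formula, using the flow of $Y_s=R_n+sX_u$, and let $\psi_s$ be generated by $-X_{k_s}$. Since $[Y_s,X_k]=X_{Y_sk}$, we have
$$\frac d{ds}\psi_s^*Y_s=X_{(u+Y_sk_s)\circ\psi_s},$$
and the proof ends as before.

Near a free orbit in $N$, the Darboux--Carath\'eodory theorem gives coordinates with $\omega=dI\wedge d\theta+d\lambda(w)$ and $Z=\partial_\theta$. We take $I_n=I$, $w_n=w$ and $\theta_n=\theta-a_n\tau$. A function $k(\theta_n,p)$ again generates a flow that preserves $R_n$ and projects to the Hamiltonian flow of $k$. We define $A_n,S_n,T_n$ by the same Hamiltonians, omitting the last one in $S_n$ and its parameter $\sigma_*$. The proofs of (A.1)--(A.4), (S.1), (S.3), (T.1), of convergence, and of Proposition \ref{drift} use only these facts, and are unchanged.

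The measure-theoretic statements are read on the slice $N=\{\tau=0\}$ and at integer times. All the volumes are replaced by the normalized Liouville measure of $N$, which all our maps preserve. A cell meets $N$ in $q_n$ components. Each of them projects diffeomorphically onto the product of rectangles and is preserved by $S_n$. So (S.2) holds with $Q$ replaced by the component of $x$, and with $\sigma_Q\in(0,1)^{2d+2}$.

Where $b_i(I)=1$, the map $T_n$ acts on $N$ by a uniformly distributed element of the circle. So the proof of (T.2) applies to each of the at most $q_n^{21}$ components. These two statements give $\EE F_n(H_nx)=B_n(x)+o(1)$ in the proof of Lemma \ref{decor}, and the rest of Section \ref{mix} applies word for word.

Thus the time-one map $f$ of the limit field, restricted to $N$, is almost surely mixing. It is Hamiltonian, and $h_n^{-1}fh_n\to Z^a$. Zero entropy follows as in Section \ref{conv}. Suppose finally that the fixed points of the action are isolated. For every $k\ge1$ they are the only fixed points of $Z^{ka}$, and they are nondegenerate. So $(h_n^{-1}fh_n)^k$ has the same number of fixed points for large $n$, and therefore so has $f^k$. \qed

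\end{document}
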